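\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
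\DeclareMathOperator{\dlog}{dlog}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Selmer groups at the characteristic]{On $p$-Selmer groups of quadratic twists in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the average size of the $p$-Selmer group in the quadratic twist families of an elliptic curve over $\F_q(t)$ with separable $j$-invariant, where $p$ is the odd characteristic and $q$ is fixed and large in terms of $p$. The average is the Poonen--Rains value $p+1$ plus a Tamagawa ratio. The proof rests on the wild ramification of the Cassels--Tate pairing along the boundary of an explicit model of the space of Selmer classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, $q$ a power of $p$, and $E$ an elliptic curve over $K=\F_q(t)$. The heuristics of Poonen--Rains \cite{PR}, extended in \cite{BKLPR}, predict that the $\ell$-Selmer groups of elliptic curves over a global field have average size $\ell+1$, and it is natural to ask the same of the quadratic twists of one curve (\cite{PR}, Remark 1.9). For twists over function fields with a fixed large constant field, this was proved by Landesman--Levy \cite{LL}, following Ellenberg--Landesman \cite{EL}, under monodromy hypotheses and for $\ell\neq p$. Their method needs $E[\ell]$ to be \'etale and tame, so that the spaces of Selmer classes can be compared with Hurwitz spaces over $\mathbb C$. For $\ell=p$ the Selmer group lies in flat cohomology, and this comparison is not available. Here we determine the average for $\ell=p$.

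We assume that $j(E)\notin K^p$. Every non-isotrivial curve is isogenous to such a curve. Fix a finite set $\Sigma$ of places, containing $\infty$ and all places where $E$ does not have good ordinary reduction, and a nonzero $f_0\in\F_q[t]$ prime to the finite places of $\Sigma$. For $n\equiv\deg f_0 \pmod 2$, put
\[\cF_n:=\{f\in\F_q[t]\text{ squarefree of degree }n\mid f/f_0\in (K_v^\times)^2\text{ for all }v\in\Sigma\}.\]
We write $E_f$ for the twist of $E$ by $f$. Every quadratic twist of $E$ lies in one of finitely many such families, attached to $E$ or to a twist of $E$ by primes in $\Sigma$. Let $\mathrm{Ver}_v:E_{f_0}^{(p)}(K_v)\to E_{f_0}(K_v)$ be the Verschiebung, and define the Tamagawa ratio
\[\tau:=\prod_{v\in\Sigma}\frac{\#\ker \mathrm{Ver}_v}{\#\coker \mathrm{Ver}_v}\in p^{\Z}.\]
The main result, proved in Section 5.4, is the following.

\begin{theorem}\label{main1}
There are constants $q_0$ and $c>0$, depending only on $p$, such that the following hold for $q\geq q_0$.
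\begin{enumerate}
\item As $n\to\infty$,
\[\frac1{\#\cF_n}\sum_{f\in\cF_n}\#\Sel_p(E_f)=p+1+\tau+O(q^{-cn}).\]
\item If $\log_p\tau$ is even, then $\Sel_p(E_f)=0$ for a proportion at least $1-\frac{p+\tau}{p^2-1}-o(1)$ of the $f\in\cF_n$. If it is odd, then $\Sel_p(E_f)\cong\Z/p$ for a proportion at least $1-\frac{1+\tau}{p^3-p}-o(1)$.
\end{enumerate}
\end{theorem}

Thus the average always exceeds $p+1$. The excess comes from the Frobenius isogeny, and is often very small. For example, let $f_0=1$ and let $E$ be semistable, with minimal discriminant of degree $12N$ and with $m$ places of split multiplicative reduction. Comparing Haar measures gives $\tau=p^mq^{-(p-1)N}$. Note also that a twist with $\Sel_p(E_f)=0$ has rank $0$ and satisfies the Birch--Swinnerton-Dyer conjecture, by \cite{KT}.

To our knowledge, the average size of $\Sel_p$ over a fixed field of characteristic $p\geq5$ had not been determined, or bounded, either for twists of a non-isotrivial curve or for all elliptic curves. For the latter family, de Jong \cite{dJ} bounded the average of $\Sel_3$, and Achenjang \cite{Ac} bounded that of $\Sel_2$ in characteristic $2$. Bhargava--Shankar--Wang \cite{BSW} computed the average of $\Sel_m$ for $m\leq5$ in characteristic prime to $6m$. We treat only the first moment, and our $q_0$ is not explicit.

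The theorem comes from a study of the Selmer group $\Sel^V(E_f)$ of the Verschiebung, and of the Cassels--Tate pairing on it. The geometric results are as follows.

\begin{theorem}\label{main2}
Restrict $f$ to a sufficiently fine congruence class, and fix the localizations at $\Sigma$ of the Selmer classes considered.
\begin{enumerate}
\item {\rm(Prop.\ \ref{equation}, \ref{residue})} The classes in $\Sel^V(E_f)$ are parametrized by the solutions $z$ of an equation
\[[Hf^{(p-1)/2}z^p]_0=z+l\]
in a space of truncated Laurent series. Up to sign and an additive constant, the pairing of two classes is the trace of an explicit polynomial $Q(f,z_1,z_2)$.
\item {\rm(Prop.\ \ref{clean})} The variety of triples $(f,z_1,z_2)$ has a model on which the derived direct image of the Artin--Schreier sheaf $\sL_\psi(Q)$ vanishes at each point of the special fiber satisfying an explicit non-divisibility condition.
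\item {\rm(Prop.\ \ref{two})} On an open set $Z$ of triples, whose $\F_q$-points over squarefree $f$ correspond to the pairs of independent classes, $H^i(Z,\sL_\psi(Q))=0$ for all $i\leq 4cn$, when $n$ is large.
\end{enumerate}
\end{theorem}

Part (i) builds on the explicit $p$-descent of Voloch \cite{Vo} and Ulmer \cite{Ul}. Our counting of classes and pairings has number field antecedents in the averages of $3$-isogeny Selmer groups in \cite{BKLS}, and in Smith's work \cite{Sm} on the pairing for $2$-isogenies. The test for wild ramification in (ii) is in the spirit of the dilatations of Abbes--Saito \cite{AS}. To pass from (ii) to (iii) we must show that the condition in (ii) fails only in codimension proportional to $n$. This is the purpose of Section 3. It plays the role of the bound on the singular locus in the point counts of Hooley and Katz \cite{Ho}.

\medskip
{\bf Notation.} We put $\kappa=(p-1)/2$, $R=\F_q[t]$ and $k=\overline{\F}_q$. For $x\in k((1/t))$, the symbol $x=O(t^m)$ means $\deg x\leq m$, a prime denotes $d/dt$, and $\Res x$ is the residue of $x\,dt$ at $\infty$. The Cartier operator $C$ satisfies $C(x^p\omega)=xC\omega$ and $(\Res C\omega)^p=\Res\omega$. We write $\Tr$ for the trace from a finite field to $\F_p$, and fix a nontrivial character $\psi$ of $\F_p$. Cohomology of fields is flat cohomology. Cohomology of varieties is $\ell$-adic cohomology over $k$, with $\ell\neq p$. The integer $n$ is always large, and $O(1)$ may depend on $E,\Sigma,f_0$.

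\section{The space of Selmer classes}

\subsection{Descent through the Frobenius isogeny}

Let $f\in\cF_n$. The kernels $\Phi$ of Frobenius and $V$ of Verschiebung are Cartier dual to each other, and we have an exact sequence
\[0\to\Phi\to E_f[p]\to V\to0 .\]
The Kummer image $L_v\subset H^1(K_v,E_f[p])$ is its own annihilator under the symmetric cup product pairing (\cite{Mi}, III.7.8; see \cite{PR}, Section 4). Hence its inverse image $L_v^\Phi\subset H^1(K_v,\Phi)$ and its image $L_v^V\subset H^1(K_v,V)$ are exact annihilators of each other. These local conditions define the isogeny Selmer groups $\Sel^\Phi$ and $\Sel^V$. For $v\notin\Sigma$ and $v\nmid f$, the group $L^V_v$ consists of the unramified classes. For $v\mid f$, the curve acquires good ordinary reduction over $K_v(\sqrt f)$ and inertia acts on $V$ through $-1$, so $V(K_v)=0$ and $L_v^V=0$.

We use Poitou--Tate duality for a finite commutative group scheme and its dual (\cite{GA}, 4.11; \cite{Ce}). It says that the images of the two global groups $H^1$ in the restricted products of the local ones are exact annihilators, and that the locally trivial part of $H^2$ of one is dual to the locally trivial part of $H^1$ of the other. For $\Phi$ and $V$ these locally trivial parts vanish, because over an extension of degree prime to $p$ the groups become $\mu_p$ and $\Z/p$. In particular the cokernel of $H^1(K,\Phi)\to\bigoplus_vH^1(K_v,\Phi)/L_v^\Phi$ is dual to $\Sel^V$, and the same holds with $\Phi$ and $V$ exchanged.

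It also follows that each $\alpha\in\Sel^V$ lifts to some $x\in H^1(K,E_f[p])$. Choose local lifts $x_v\in L_v$, and $y_v\in H^1(K_v,\Phi)$ mapping to $x-x_v$. The Cassels--Tate pairing (compare \cite{MS}) is
\[\langle\alpha,\beta\rangle:=\sum_v\mathrm{inv}_v(y_v\cup\beta)\in\F_p\qquad(\beta\in\Sel^V).\]

\begin{lemma}\label{descent}
Put $\tau_f=\#\Sel^\Phi/\#\Sel^V$. Then $\dim\Sel_p(E_f)\equiv\log_p\tau_f\pmod 2$, and
\[\#\Sel_p(E_f)=\tau_f+(p+1)\,\tau_f\,(\#\Sel^V-1)+\tau_f\sum_{(\alpha,\beta)}\psi(\langle\alpha,\beta\rangle),\]
where the sum is over the linearly independent pairs in $\Sel^V$.
\end{lemma}

\begin{proof}
By duality, $\alpha$ lifts to $\Sel_p(E_f)$ if and only if $\langle\alpha,\cdot\rangle=0$. The kernel of $\Sel_p(E_f)\to\Sel^V$ is $\Sel^\Phi$, as $V(K)=0$. Therefore $\#\Sel_p(E_f)$ is $\tau_f$ times the sum of $\psi(\langle\alpha,\beta\rangle)$ over all pairs.

The classes $x-x_v$ and $x_v$ have cup square zero, so $(x-x_v)\cup x_v=\frac12\,x\cup x$ over $K_v$. The sum of the local invariants is zero, so the pairing is alternating. This gives the parity. It also shows that each of the $1+(p+1)(\#\Sel^V-1)$ dependent pairs contributes $1$.
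\end{proof}

\subsection{The pairing in Artin--Schreier coordinates}

By Kummer theory, the kernel of the Verschiebung of $E$ is the kernel of $x\mapsto Hx^p-x$ on $\G_a$, for some $H\in K^\times$ defined up to $(p-1)$-th powers. We may take $H\in R$, with the finite places of $\Sigma$ as its prime factors. For the twist we then have $V=\ker\wp$, where
\[\wp(x):=Px^p-x,\qquad P=P(f):=Hf^\kappa .\]
Thus $H^1(K,V)=K/\wp K$, and likewise over $K_v$.

Let $\eta_0^{p-1}=H$, $\eta=\eta_0\sqrt f$ and $K'=K(\eta_0,\sqrt f)$. The degree of $K'/K$ is prime to $p$ and independent of $f$. Over $K'$, multiplication by $\eta$ identifies $V$ with $\Z/p$, and the class of $G$ with the Artin--Schreier class of $\eta G$. Then $E[p]$ is an extension of $\Z/p$ by $\mu_p$, and has a class in $K'^\times/K'^{\times p}$. Let $\theta$ be the logarithmic differential of this class. We have $\theta\neq0$, since a point of order $p$ on $E$ over a separable extension would force $j(E)\in K^p$. The extension class depends quadratically on the chosen generator $1/\eta$ of $V$. Hence
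\[\eta^2\theta=f\vartheta\,dt\]
for some $\vartheta\in K^\times$ which is independent of $f$ and regular outside $\Sigma$. The relation $C\theta=\theta$ reads $C(H^2\vartheta\,dt)=\vartheta\,dt$.

Let $x$ be an $E[p]$-torsor over $K'$ or over a completion of $K'$, and identify $x/\mu_p$ with the scheme $\xi^p-\xi=g$. The fiber of $x$ over a root $\xi$ is a $\mu_p$-torsor over the separable closure. Let $\omega_\xi$ be the logarithmic differential of its class. As $\omega_{\xi+1}=\omega_\xi+\theta$, the differential
\[\nu(x,g):=\xi^p\theta-\omega_\xi\]
is independent of $\xi$, hence defined over the base field. It satisfies $\nu-C\nu=g\theta$. Adding $\zeta^p-\zeta$ to $g$ adds $\zeta^p\theta$ to $\nu$, and adding a $\mu_p$-torsor $y$ to $x$ subtracts $\dlog y$.

For $G_1,G_2\in K_v$ with classes in $L_v^V$, choose $x_v\in L_v$ lifting the class of $G_1$, and put
\[c_v(G_1,G_2):=[K':K]^{-1}\sum_{w\mid v}\Tr\Res_w\bigl(\eta G_2\cdot\nu(x_v,\eta G_1)\bigr).\]
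Recall that the local pairing of $y\in H^1(\mu_p)$ with the Artin--Schreier class of $g$ is $\Tr\Res_w(g\dlog y)$, up to a universal sign (\cite{Se}, XIV, \S5). Since Kummer images are isotropic, $c_v$ is independent of the choices.

\begin{lemma}\label{local}
\begin{enumerate}
\item If $G_1,G_2\in K$ are integral outside $\Sigma$ and represent $\alpha_1,\alpha_2\in\Sel^V$, then $\pm\langle\alpha_1,\alpha_2\rangle=\sum_{v\in\Sigma}c_v(G_1,G_2)$.
\item For $x_1,x_2\in K_v$, the difference $c_v(G_1+\wp x_1,G_2+\wp x_2)-c_v(G_1,G_2)$ equals
\[\Tr\Res_v\bigl((Px_1^p(G_2+\wp x_2)-x_2G_1)f\vartheta\,dt\bigr).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Compute the pairing over $K'$. We may take $\dlog y_v=\nu(x_v,\eta G_1)-\nu(x,\eta G_1)$, and the second term contributes nothing, by the residue theorem. At a place $w$ not above $\Sigma$, the curve has good ordinary reduction and $x_v$ extends to a torsor over $\cO_w$. So $\theta$ and $\omega_\xi$ are logarithmic differentials of units, while $\xi$ and $\eta G_2$ are integral. The residue at $w$ is therefore zero.

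(ii) This follows from the listed properties of $\nu$ and from $\Tr\Res_w((\zeta^p-\zeta)\nu)=\Tr\Res_w(\zeta(C\nu-\nu))$.
\end{proof}

\subsection{The equation of the space}

For $v\in\Sigma$, a square root of $f/f_0$ in $K_v$ identifies $E_f$ with $E_{f_0}$. So the finite group $\Lambda:=\prod_{v\in\Sigma}L_v^V$ and the number $w_0:=\prod_{v\in\Sigma}\#V(K_v)$ do not depend on $f$, and $\tau=w_0/\#\Lambda$. For each $\lambda\in\Lambda$, fix representatives in $K_v$ of its components for the curve $E_{f_0}$. Dividing them by $\sqrt{f/f_0}$ gives representatives $G_v^\lambda$ for $E_f$. The numbers $c_v(G_v^{\lambda_1},G_v^{\lambda_2})$ do not depend on $f$, and $\deg G^\lambda_\infty\leq-n/2+O(1)$. We now make three choices.

First, multiplying $H$ by $g^{p-1}$ multiplies $\vartheta$ by $g^2$ and divides $G_v^\lambda$ by $g$. So we may assume that $\vartheta\in R$ and $\vartheta G_v^\lambda\in\cO_v$ for all finite $v\in\Sigma$.

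Second, let $M=\lfloor n/2\rfloor+M_0$, with the constant $M_0$ so large that
\begin{equation}\label{sizeM}
\kappa n+\deg H\leq(p-1)M,\qquad t^{n-M-1}\vartheta W=O(t^{-2})
\end{equation}
for all $W\in kG_\infty^\lambda+O(t^{-M-1})$. Then $x\mapsto Px^p$ is a contraction of $t^{-M-1}\cO_\infty$, so $\wp$ is bijective there. It is also bijective on $\cO_v$ for $v\mid P$. Let $X$ be the space with basis $t^{-1},\dots,t^{-M}$, regarded as an affine space. We decompose a Laurent series as
\[x=[x]_++[x]_0+[x]_-,\qquad [x]_+\in k[t],\quad [x]_0\in X,\quad [x]_-=O(t^{-M-1}).\]

Third, let $T:=\{\varphi\in\fm R\mid\deg\varphi\leq n-e\}$, where $e$ is a large constant and $\fm$ is a fixed high power of the product of the finite primes in $\Sigma$. Then $\cF_n$ is the set of squarefree elements in a bounded number of cosets of $T$. \emph{We fix one such coset $\cA$.} For $\fm$ and $e$ large enough, and with the square roots chosen continuously, $G_v^\lambda\bmod\cO_v$ and $[G_\infty^\lambda]_0$ are constant on $\cA$. Let $G^\lambda=O(t^{-1})$ be the rational function with the polar part of $G_v^\lambda$ at each finite $v\in\Sigma$ and no other poles. Put $W^\lambda=-[G_\infty^\lambda]_0$. Enlarging $\fm$ and $e$ if necessary, we have
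\begin{equation}\label{sizeT}
\vartheta G^\lambda\in R,\qquad \fm G^\lambda\in R,\qquad \varphi W^\lambda=O(t^{n-M-1})\quad(\varphi\in T).
\end{equation}

Put $l_\lambda=[G^\lambda]_0+W^\lambda$, and consider the following equation for $z\in X$:
\begin{equation}\label{maineq}
[Pz^p]_0=z+l_\lambda .
\end{equation}
It says that $\wp z=G+W$, where
\[G:=[Pz^p]_++G^\lambda,\qquad W:=[Pz^p-G^\lambda]_-+W^\lambda .\]
Its Jacobian matrix in $z$ is $-1$, so it defines a scheme \'etale over the affine space $\cA$.

\begin{proposition}\label{equation}
Let $f\in\cA\cap\cF_n$. Then $z\mapsto G$ maps the $\F_q$-solutions of \eqref{maineq} onto the set of classes in $\Sel^V$ with localization $\lambda$, and each fiber has $w_0$ elements. Moreover $\tau_f=\tau$.
\end{proposition}

\begin{proof}
The class of $G$ has localization $\lambda$, because $G=\wp z-W$ and $-W\equiv G_\infty^\lambda$ modulo $t^{-M-1}\cO_\infty$. Conversely, by partial fractions, a Selmer class with localization $\lambda$ has a representative $G\in G^\lambda+R$. Write $G=G_\infty^\lambda+\wp x$ in $K_\infty$. Then $z=[x]_0$ is a solution, and it gives the representative $G-\wp[x]_+$.

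Now $X(\F_q)$ is the cokernel of the injection
\[K\to K_\infty/t^{-M-1}\cO_\infty\oplus\bigoplus_{v\neq\infty}K_v/\cO_v,\]
and $\wp$ induces an endomorphism $\wp_X$ of it. The snake lemma gives an exact sequence
\[0\to\bigoplus_{v\in\Sigma}V(K_v)\to\ker\wp_X\to H^1(K,V)\xrightarrow{\ \iota\ }\bigoplus_vH^1(K_v,V)/L_v^0\to\coker\wp_X\to0,\]
where $L_v^0=0$ for $v\in\Sigma$ and $L_v^0=L_v^V$ otherwise. This gives the size of the fibers. As $X(\F_q)$ is finite, it also gives $\#\ker\iota/\#\coker\iota=1/w_0$. Replacing $L_v^0$ by $L_v^V$ multiplies this ratio by $\#\Lambda$. The kernel then becomes $\Sel^V$, and the cokernel becomes the dual of $\Sel^\Phi$.
\end{proof}

\begin{proposition}\label{residue}
Let $f\in\cA\cap\cF_n$, and let $z_1,z_2$ be $\F_q$-solutions of \eqref{maineq} for $\lambda_1,\lambda_2$, with classes $\alpha_1,\alpha_2$. Put
\[Q(f,z_1,z_2):=\Res\bigl((Pz_1^pG_2+W_1z_2)f\vartheta\bigr).\]
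Then $\pm\langle\alpha_1,\alpha_2\rangle-\Tr Q$ depends only on $\lambda_1,\lambda_2$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{local}. For finite $v\in\Sigma$ we have $G_i\in G_v^{\lambda_i}+\wp\cO_v$, and part (ii) gives $c_v(G_1,G_2)=c_v(G_v^{\lambda_1},G_v^{\lambda_2})$. In the same way, \eqref{sizeM} gives $c_\infty(-W_1,-W_2)=c_\infty(G_\infty^{\lambda_1},G_\infty^{\lambda_2})$. Finally $G_i=-W_i+\wp z_i$, so $c_\infty(G_1,G_2)-c_\infty(-W_1,-W_2)=\Tr Q$.
\end{proof}

\subsection{Independence as an open condition}

For $h\leq M/2$, let $X(h)$ be the set of $z\in X$ such that
\[Bz=A+O(t^{h-M-1})\]
for some polynomials $A,B$ with $B\neq0$ and $\deg B\leq h$. This is a rank condition, so $X(h)$ is a closed cone. Clearly $X(h)+X(h')\subset X(h+h')$, and $l_\lambda\in X(O(1))$. The fraction $A/B$ is determined by $z$, because for two choices the polynomial $A_1B_2-A_2B_1$ has negative degree. So there is a unique choice with $B$ monic and prime to $A$. Counting parameters gives $\dim X(h)\leq2h$.

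\begin{lemma}\label{indep}
Let $z_1,z_2$ solve \eqref{maineq} for $\lambda_1,\lambda_2$ and the same $f\in\cA(k)$. Let $h\leq M/3p$ exceed a suitable constant.
\begin{enumerate}
\item If $z_2-\zeta z_1\in X(h)$ with $\zeta\in k\setminus\F_p$, then $z_1\in X((p+1)h+O(1))$.
\item Suppose that $f\in\cF_n$ and that $z_1,z_2$ are defined over $\F_q$. An $\F_p$-linear combination $z$ of $z_1,z_2$ lies in $X(h)$ if and only if the same combination of their classes is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{sizeM}, the map $z\mapsto[Pz^p]_0$ sends $X(h)$ into $X(ph)$. Hence $z_2-\zeta^pz_1\in X(ph+O(1))$. Now subtract $z_2-\zeta z_1$.

(ii) We have $\wp z=G+W$ with $\fm G\in R$ and $\deg W\leq-M+O(1)$. If $z\in X(h)$, put $x=A/B$. Then $G-\wp x=\wp(z-x)-W$, so the polynomial $\fm B^p(G-\wp x)$ has degree at most $2ph-M+O(1)<0$. Thus $G=\wp x$.

Conversely let $G=\wp x$ with $x\in K$. Outside $\Sigma$ the polynomial $P$ vanishes to order at most $\kappa<p-1$, so $x$ has no poles there. Its poles at the finite places of $\Sigma$ have bounded order. Finally $\wp(z-x)=W$ forces $\deg(z-x)\leq-M+O(1)$. Hence $z\in X(O(1))$.
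\end{proof}

\section{The kernel of the Hasse--Witt operator}

The leading part of \eqref{maineq} is the operator $z\mapsto[Pz^p]_0$. For $H=1$ it is essentially the Hasse--Witt operator of the curve $y^2=f$. In this section $f\in k[t]$ is any nonzero polynomial of degree at most $n$, and we put
\[\cK(f):=\{z\in X\mid[Pz^p]_0=0\}.\]
For $z\in\cK(f)$ we write $Pz^p=G+W$ with $G\in k[t]$ and $W=O(t^{-M-1})$. We define a rational function $\Gamma$ and a polynomial $N$ by
\begin{equation}\label{defN}
\Gamma:=G/P,\qquad N\,dt:=C(PGf\vartheta\,dt).
\end{equation}
Let $\cK_0(f)\subset\cK(f)$ be the subspace where $\Gamma'=0$. We put $r=\dim\cK(f)$, $r_0=\dim\cK_0(f)$ and
\[\delta=\delta(f):=n-\#\{\text{distinct roots of }f\}.\]

\subsection{The dimension of the kernel}

\begin{lemma}\label{dim}
\begin{enumerate}
\item We have $r_0\leq\delta/2+O(1)$ and $\cK_0(f)\subset X(\delta/2+O(1))$, the latter when $\delta\leq n/4$.
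\item Let $S$ be an irreducible variety of polynomials $f$ on which $\delta,r,r_0$ are constant. If $r>r_0$, then $\dim S\leq n-\delta-2r+r_0+O(1)$. In all cases $\dim S\leq n-2r+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $B^p$ be the largest $p$-th power dividing $P$. Since $\lfloor\kappa m/p\rfloor\leq(m-1)/2$ for $m\geq1$, we have $\deg B\leq(\delta-n+\deg f)/2+O(1)$. If $\Gamma'=0$, then $\Gamma=(A/B)^p$ for a polynomial $A$, and $z-A/B=(W/P)^{1/p}$ has degree at most $-M+(n-\deg f)/2+O(1)$. Both assertions follow.

(ii) Write the general member of $S$ as a constant times $\prod(t-b)^{m_b}$. We regard an open part of $S$ as the image of a variety in the space of this constant and the $n-\delta$ distinct roots $b$. In particular $\dim S\leq n-\delta+1$, which settles the case $r=r_0$.

Suppose $r>r_0$. At a general point of this variety, consider the tangent vectors $(\dot b)$ that fix the constant and the common roots of $f$ and $H$. The linear map $z^p\mapsto[Pz^p]_0$ has constant rank, so its derivative sends its kernel into its image. The linear forms on $X$ are $x\mapsto\Res(\nu x)$ with $\nu\in k[t]$, $\deg\nu<M$, and an $r$-dimensional space of these $\nu$ kills the image. For such $\nu$ and for $z\in\cK(f)$, we get $\Res(\nu(G+W)\dot P/P)=0$. The term with $W$ has no residue, so
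\[\sum_bm_b\,\nu(b)G(b)\,\dot b=0 .\]
Let $\rho$ be the product of the distinct linear factors of $P$. Then $\gamma:=\rho P\Gamma'=-\rho P(W/P)'$ is a polynomial of degree less than $\deg\rho-M$, and $\gamma(b)=-\kappa m_bG(b)\rho'(b)$ when $H(b)\neq0$. The condition becomes $\sum_b(\nu\gamma)(b)\,\dot b/\rho'(b)=0$.

The $\gamma$ form a space of dimension $r-r_0$. Comparing degrees, we see that the products $\nu\gamma$ span a space of dimension at least $2r-r_0-1$. They have degree less than $\deg\rho$, so they are determined by their values at the roots of $\rho$. We thus have $2r-r_0-O(1)$ independent conditions on the tangent vectors. This proves the first bound, and with (i) it implies the second.
\end{proof}

\subsection{Non-vanishing at the branch points}

Let $\Omega(f)$ be the set of simple roots of $f$ that are not roots of $H\vartheta$. It has at least $n-2\delta-O(1)$ elements.

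\begin{proposition}\label{generic}
There is a constant $0<c_0\leq1/10p$, depending only on $p$, with the following property. For large $n$ there is a closed set $\Delta\ni0$ of polynomials of degree at most $n$, defined over $\F_q$ and of dimension at most $(1-c_0)n+1$, such that every $f\notin\Delta$ satisfies $\delta(f)\leq c_0n$ and:
\begin{enumerate}
\item If $z\in\cK(f)\setminus\cK_0(f)$, then $G$ has fewer than $n/4$ zeros in $\Omega(f)$.
\item If $z_1,z_2\in\cK(f)$ are linearly independent modulo $\cK_0(f)$ and $\zeta\in k$, then $N_1G_2-\zeta N_2G_1$ has fewer than $n/4$ zeros in $\Omega(f)$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. We differentiate a supposed relation by moving a few of the roots of $f$. These motions act on a space of exact differentials of dimension $p-1$, and we show that the action is absolutely irreducible.

\subsubsection{Small functions and short derivations}

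It suffices to bound the dimension of the constructible set where (i) or (ii) fails. If no $c_0$ exists, there is a sequence of data $(H,\vartheta,M,n)$, with $n\to\infty$ and with $\deg(H\vartheta)$ and $M-n/2$ both $o(n)$, for which this set contains an irreducible variety of dimension at least $n-o(n)$. Fix a non-principal ultrafilter on the set of indices. From now on each object is a sequence, with the index suppressed. A statement is true if it holds on a set in the ultrafilter, and $o(n)$ refers to the limit along the ultrafilter.

Let $f$ be the generic point of our variety, and let $\Omega=\Omega(f)$. Then $\delta(f)=o(n)$, so $\#\Omega$ and $\deg f$ are $n-o(n)$. By \emph{almost all} $b$ we mean all but $o(n)$ elements of $\Omega$. Let $L$ be the function field of the variety with $\Omega$ adjoined. Later we adjoin $o(n)$ further algebraic elements, and everything said here remains valid. A rational function is \emph{small} if its numerator and denominator have degree $o(n)$. A nonzero small function is a unit at almost all $b$. The small elements of $L(t^p)$ form a field $\mathbb L$.

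Let $\cS\subset L$ be a set of $o(n)$ elements which generates $L$ over $k(\Omega)$ and contains the coefficients of $f/\prod_{b\in\Omega}(t-b)$. We are free to enlarge $\cS$ by $o(n)$ elements. The $k$-derivations $D$ of $L$ that kill $\cS$ form an $L$-vector space of dimension $n-o(n)$, embedded in $L^\Omega$ by $D\mapsto(Db)_b$. We extend them to $L(t)$ by $Dt=0$. Such a $D$ is called \emph{short} if $Db=0$ for almost all $b$. By linear algebra:
\begin{equation}\label{short}
\text{if $\Omega'\subset\Omega$ and $\#\Omega'\neq o(n)$, some short $D\neq0$ kills $\Omega\setminus\Omega'$.}
\end{equation}

\subsubsection{The space of exact differentials}

Let $\cC=-(d/dt)^{p-1}:L(t)\to L(t^p)$. Its kernel consists of the derivatives. The space $L(t)/L(t^p)$ has dimension $p-1$ over $L(t^p)$, and carries the nondegenerate alternating form (compare \cite{Ra})
\[\{\Gamma,\tilde\Gamma\}:=f^p\,\cC(\Gamma\tilde\Gamma').\]
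To a class $\Gamma$ we attach $\gamma:=f^{\kappa+1}\Gamma'$. A function $\gamma$ arises in this way if and only if $\cC(f^\kappa\gamma)=0$. Let $\cE$ be the set of classes for which $\gamma$ has a numerator of degree at most $n/2+o(n)$ and a denominator of degree $o(n)$. It is a vector space over $\mathbb L$. It is stable under each short $D$, because $D\Gamma$ corresponds to $D\gamma-(\kappa+1)\gamma\,Df/f$ and $Df/f$ is small.

For $b\in\Omega$, let $\cE_b\subset L(t)/L(t^p)$ consist of the classes with $\gamma$ regular at $b$. These are the classes having a representative with a pole of order at most $\kappa$ at $b$. Over the local ring of $L(t^p)$ at $b$, the module $\cE_b$ has the basis $(t-b)^i$, $0<|i|\leq\kappa$, and the form is perfect on it. Let $e_b(\Gamma)$ be the coefficient of $(t-b)^{-\kappa}$, so that $\gamma(b)=-\kappa f'(b)^{\kappa+1}e_b(\Gamma)$. For $\Gamma\in\cE_b$ we have
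\begin{equation}\label{polar}
D\Gamma\equiv\kappa\,(Db)\,e_b(\Gamma)\,(t-b)^{-\kappa-1}\pmod{\cE_b}.
\end{equation}
Among the basis elements, $(t-b)^{-\kappa-1}$ pairs nontrivially only with $(t-b)^{-\kappa}$, and this pairing has a pole at $b$. So for $\Gamma,\tilde\Gamma\in\cE_b$,
\begin{equation}\label{pole}
\{\tilde\Gamma,D\Gamma\}\text{ has a pole at }b\iff\tilde\gamma(b)\gamma(b)\,Db\neq0 .
\end{equation}

\begin{lemma}\label{basis}
The form takes values in $\mathbb L$ on $\cE$. There is a basis $\Gamma_1,\dots,\Gamma_{p-1}$ of $\cE$ over $\mathbb L$ which is also a basis of $L(t)/L(t^p)$, and a basis of $\cE_b$ for almost all $b$.
\end{lemma}

\begin{proof}
At any point of $\Ps^1$ we can choose a local representative $\Gamma$ whose order exceeds that of $d\Gamma$. At a finite point where $f$ has order $m$, the function $f^p\Gamma\tilde\Gamma'$ then has order at least $\mathrm{ord}\,\gamma+\mathrm{ord}\,\tilde\gamma-m+1$. The operator $\cC$ creates no new poles and raises the order of a pole by at most $p-1$. So for $\Gamma,\tilde\Gamma\in\cE$, the finite poles of $\{\Gamma,\tilde\Gamma\}$ have total order $o(n)$. At infinity we find
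\begin{equation}\label{infty}
\deg\{\Gamma,\tilde\Gamma\}\leq\deg\gamma+\deg\tilde\gamma-\deg f+1.
\end{equation}
This proves the first assertion.

On polynomials $\gamma$ of degree at most $n/2+m$, the condition $\cC(f^\kappa\gamma)=0$ amounts to at most $n/2+m/p+1$ linear equations. So the solutions have dimension at least $m(p-1)/p-2$. Let $\gamma\neq0$ be a polynomial solution of least degree, and $\Gamma\in\cE$ its class. By \eqref{short} and \eqref{pole} there is a short $D$ with $\{\Gamma,D\Gamma\}\neq0$. This function is small, so \eqref{infty} gives $\deg\gamma\geq n/2-m_0$ for some $0\leq m_0=o(n)$.

Choose $m=o(n)$ with $m/(m_0+1)\to\infty$. The solutions of degree at most $n/2+m$ have at least $m(p-1)/p-2$ distinct degrees, all in an interval of length $m+m_0$. These degrees must occupy $p-1$ residue classes modulo $p$. Polynomials with incongruent degrees are independent over $L(t^p)$, so $\cE$ contains a basis $\Gamma_1,\dots,\Gamma_{p-1}$ of $L(t)/L(t^p)$. Its Gram matrix lies in $GL_{p-1}(\mathbb L)$. Hence every element of $\cE$ has coordinates in $\mathbb L$. The Gram determinant is a unit at almost all $b$, which proves the last assertion.
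\end{proof}

The failure of (i) or (ii) is witnessed over $\overline L$ by one or two elements of $\cK(f)$, and by $\zeta$. Their functions $\Gamma=G/P$ satisfy the conditions defining $\cE$, since $H^2\gamma$ is a polynomial and $\Gamma'=-(W/P)'$. By the argument just given, their coordinates are small elements of $\overline L(t^p)$. We adjoin $\zeta$ and the coefficients of these coordinates to $L$. The witnesses now lie in $\cE$.

\subsubsection{Irreducibility}

\begin{lemma}\label{quadric}
Let $\Gamma,\tilde\Gamma\in\cE$ be nonzero, and let $\Pi$ be a binary quadratic form with small coefficients in $L(t)$. If $\Pi(\gamma,\tilde\gamma)$ vanishes at almost all $b$, then it is zero.
\end{lemma}

\begin{proof}
Suppose it is not zero. Its numerator has degree at most $n+o(n)$, so it is a small multiple of $f$. After rescaling, $f=\Pi(\gamma,\tilde\gamma)$. By Euler's identity and symmetry we may assume that $\Pi_2:=\partial\Pi/\partial\tilde\gamma$ is nonzero at $(\gamma,\tilde\gamma)$. Write $\gamma=A/B$ and $\tilde\gamma=\tilde A/B$ with $B$ small, and put the coefficients of $B$ and $\Pi$ into $\cS$.

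A derivation $D$ killing $\cS$, short or not, is determined by $Df$, hence by $(DA,D\tilde A)$. So those with $DA=0$ form a space of dimension at least $n/2-o(n)$. Their values $D\tilde A$ fill a subspace of codimension $o(n)$ in a space of all polynomials of degree at most $n/2+o(n)$. Applying $D$ to $\cC(f^\kappa\gamma)=0$ gives $\cC(g\,D\tilde A)=0$, where $g=f^{\kappa-1}\gamma\,\Pi_2/B\neq0$. But $\cC(gt^j)\neq0$ for some $0\leq j<p$, and then the subspace meets $t^jL[t^p]$ only in $0$. Its codimension is thus at least $n/2p-o(n)$, a contradiction.
\end{proof}

For a short $D$, let $\hat D$ be the $\mathbb L$-linear endomorphism of $\cE$ which agrees with $D$ on $\Gamma_1,\dots,\Gamma_{p-1}$. Then $\hat D\Gamma=D\Gamma$ as soon as $\cS$ contains the coefficients of the coordinates of $\Gamma$.

\begin{lemma}\label{burnside}
For every choice of $\cS$, the $\hat D$ generate the algebra $\End_{\mathbb L}(\cE)$.
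\end{lemma}

\begin{proof}
The algebra they generate can only shrink as $\cS$ grows, so we may assume that it no longer changes.

Suppose it preserves a nonzero proper subspace. Take a nonzero $\Gamma$ in this subspace and a nonzero $\tilde\Gamma$ orthogonal to the subspace. After enlarging $\cS$, we have $\{\tilde\Gamma,D\Gamma\}=0$ for all short $D$. By \eqref{short} and \eqref{pole}, $\gamma\tilde\gamma$ vanishes at almost all $b$. This contradicts Lemma \ref{quadric}. So the action is irreducible.

By the density theorem, it remains to exclude a non-scalar $A\in\End_{\mathbb L}(\cE)$ commuting with all $\hat D$. The minimal polynomial $\chi$ of such an $A$ is irreducible of degree $m$, with $2\leq m<p$, hence separable. Enlarge $\cS$ so that $DA\Gamma_i=AD\Gamma_i$ for all $i$. For almost all $b$, the map $A$ preserves $\cE_b$. If moreover $Db\neq0$, then \eqref{polar} gives
\[e_b(A\Gamma_i)\,(t-b)^{-\kappa-1}\equiv e_b(\Gamma_i)\,A\bigl((t-b)^{-\kappa-1}\bigr)\pmod{\cE_b}.\]
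By \eqref{short}, it follows that for almost all $b$ we have $e_b\circ A=\xi_b\,e_b$ with $\xi_b\in L$.

Let $\gamma_j$ be the function attached to $A^j\Gamma_1$, for $0\leq j<m$. Then $\gamma_j(b)=\xi_b^j\gamma_0(b)$. For a root $\xi$ of $\chi$, write $\chi(y)/(y-\xi)=\sum_ja_j(\xi)y^j$, and put
\[g_\xi=\sum_ja_j(\xi)\gamma_j,\qquad\Pi=\prod_\xi g_\xi .\]
The $\gamma_j$ are independent over $L(t^p)$, and $L(t)$ is linearly disjoint from the separable closure of $L(t^p)$. Hence $\Pi\neq0$. Also $\Pi$ is a form of degree $m$ in the $\gamma_j$ with coefficients in $\mathbb L$, so its numerator has degree at most $mn/2+o(n)$.

At almost all $b$, the roots $\xi$ expand as power series in $t-b$ with distinct constant terms, one of which is $\xi_b$. For the other $m-1$ roots we have $g_\xi(b)=0$. Thus $\Pi$ has at least $(m-1)n-o(n)$ zeros counted with multiplicity. This forces $m=2$, and then $\Pi$ contradicts Lemma \ref{quadric}.
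\end{proof}

\subsubsection{End of the proof}

For $\Gamma\in\cE_b$, represented with a pole of order at most $\kappa$, put $\varrho_b(\Gamma)=\Res_b(\Gamma H^2\vartheta\,dt)$. This is well defined, since $\kappa<p$. Let $\phi_b$ denote either $e_b$ for all $b$, or $\varrho_b$ for all $b$. In both cases $\phi_b\neq0$, and $\phi_b(g\Gamma)=g(b)\phi_b(\Gamma)$ for $g\in L(t^p)$ regular at $b$. Also $\phi_b(D\Gamma)=D\phi_b(\Gamma)$ when $Db=0$.

\begin{lemma}\label{relation}
Let $\Gamma,\tilde\Gamma\in\cE$ have coordinate vectors $x,\tilde x\in\mathbb L^{p-1}$. Let $\Omega'\subset\Omega$, and suppose that
\[u_b\phi_b(\Gamma)+\tilde u_b\phi_b(\tilde\Gamma)=0\qquad(b\in\Omega'),\]
where $u_b,\tilde u_b$ are $p$-th powers in $L$. Then $u_bx(b)+\tilde u_b\tilde x(b)=0$ for almost all $b\in\Omega'$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the set of $A\in\End_{\mathbb L}(\cE)$ such that $u_b\phi_b(A\Gamma)+\tilde u_b\phi_b(A\tilde\Gamma)=0$ for almost all $b\in\Omega'$. It is an $\mathbb L$-subspace containing $1$. For $A$ in a basis of $\mathfrak a$, put the coefficients of the coordinates of $A\Gamma$ and $A\tilde\Gamma$ into $\cS$. A short $D$ kills $u_b$, $\tilde u_b$ and almost all $b$. Applying it to the relation gives $\hat D\mathfrak a\subset\mathfrak a$. By Lemma \ref{burnside}, $\mathfrak a$ contains all matrix units. The assertion follows, because for almost all $b$ some $\phi_b(\Gamma_i)$ is nonzero.
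\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
For $z\in\cK(f)$ and $b\in\Omega$, the definitions give
\[G(b)=H(b)f'(b)^\kappa e_b(\Gamma),\qquad N(b)^p=f'(b)^p\varrho_b(\Gamma).\]
For the second formula, note that $N\,dt=f\,C(\Gamma H^2\vartheta\,dt)$. Lemma \ref{relation}, with $\phi_b=e_b$ and $(u_b,\tilde u_b)=(1,0)$, shows that a nonzero $\Gamma\in\cE$ has $e_b(\Gamma)\neq0$ for almost all $b$. So (i) cannot fail.

Suppose (ii) fails, and let $\Gamma,\tilde\Gamma$ be the classes attached to $z_1,z_2$. On a set $\Omega'$ of at least $n/4$ points,
\[e_b(\tilde\Gamma)^p\varrho_b(\Gamma)=\zeta^pe_b(\Gamma)^p\varrho_b(\tilde\Gamma).\]
By Lemma \ref{relation}, $e_b(\tilde\Gamma)^px(b)=\zeta^pe_b(\Gamma)^p\tilde x(b)$ for almost all $b\in\Omega'$. The $2\times2$ minors of $(x,\tilde x)$ are small and vanish at almost all $b\in\Omega'$, so they are zero. Hence $\tilde\Gamma=g\Gamma$ with $g\in\mathbb L^\times$. The relation now says that $g(b)^{p-1}=\zeta^p$ for almost all $b\in\Omega'$. Therefore $g^{p-1}=\zeta^p$, and $g$ is a constant. Then $z_2-g^{1/p}z_1\in\cK_0(f)$, contrary to the hypothesis of (ii).
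\end{proof}

\section{A model of the space of pairs}

\subsection{The model}

Put $h_1=\lfloor n/7p\rfloor$ and $h_2=\lfloor c_0n/10\rfloor$. Fix $\lambda_1,\lambda_2\in\Lambda$, and write $l_i=l_{\lambda_i}$. With a view to the squarefree sieve, we also fix a monic $u\in R$ prime to $\fm$, with
\[\deg u\leq c_0n/40 .\]
The multiples of $u^2$ in $\cA$ form an affine space $\cA_u=f_*+T_u$, where $T_u=T\cap u^2R$. Its dimension is $d=n-2\deg u+O(1)$. We define three varieties, all \'etale over $\cA_u$:
\begin{align*}
Z_1&:=\{(f,z_1)\mid f\in\cA_u,\ z_1\notin X(h_1),\ [Pz_1^p]_0=z_1+l_1\},\\
Z_2&:=\{(f,z_1,z_2)\mid(f,z_1)\in Z_1,\ [Pz_2^p]_0=z_2+l_2\},\\
Z&:=\{(f,z_1,z_2)\in Z_2\mid z_2\notin kz_1+X(h_2)\}.
\end{align*}
The last condition is open. Indeed, since $z_1\notin X(h_2)$, it says that no nontrivial linear combination of $z_1$ and $z_2$ lies in the closed cone $X(h_2)$.

Now we homogenize. For $s\in\A^1$ and $\varphi_0\in T_u$, put $f=s^2f_*+\varphi_0$ and $P=P(f)$. Let $Y_1$ be the scheme of $(s,\varphi_0,z_1)$ with $z_1\notin X(h_1)$ and
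\[[Pz_1^p]_0=s^{p-1}(z_1+l_1).\]
Let $Y_2\subset Y_1\times\Ps^M$ be defined, in homogeneous coordinates $(z_2:a)$ on $\Ps^M$, by
\[[Pz_2^p]_0=(as)^{p-1}(z_2+al_2).\]
The functions $(s,f/s^2,z_1,z_2/a)$ identify the open set $s\neq0$ of $Y_1$ with $\G_m\times Z_1$, and the open set $as\neq0$ of $Y_2$ with $\G_m\times Z_2$. We denote the latter open immersion by $J$, and put
\[\sF:=RJ_*\sL,\]
where $\sL$ is the pull-back of the Artin--Schreier sheaf $\sL_\psi(Q)$ on $Z_2$.

On the special fiber $s=0$ we have $f\in T_u$, so $f=\fm u^2f_1$ for a polynomial $f_1$. If $f\neq0$, then $z_1,z_2\in\cK(f)$, and we have the polynomials $G_i,N_i$ of \eqref{defN}. Every element of $\Omega(f)$ is a root of $f_1$.

\subsection{Wild ramification along the special fiber}

\begin{proposition}\label{clean}
Let $y\in Y_2(k)$ be a point with $s=0$ and $f\neq0$. If $f_1$ does not divide $N_1G_2-a^{p-1}N_2G_1$, then $\sF_y=0$.
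\end{proposition}

\begin{proof}
We move $f$ in a direction $\varphi\in T_u$ by an amount so small that $Q$ changes by a regular function, and we compute this function at $y$. By smooth base change we may replace $Y_2$ by the $\G_m$-torsor $Y$ over it on which $z_2$ and $a$ are functions.

\emph{The correspondence.} Put $\sigma=as^2$, $\epsilon=\sigma(as)^{p-1}$, $b_1=a^{p-1}$ and $b_2=1$. Note that $\sigma^p=\epsilon s^{p-1}$. For $x\in\A^1$ and $v_1,v_2\in X$, put
\[f^\dagger=f+\epsilon x\varphi,\qquad z_i^\dagger=z_i+\sigma b_iv_i,\qquad P^\dagger=P(f^\dagger).\]
Let $I\subset Y\times\A^1\times X^2$ be defined by the polynomial equations
\begin{equation}\label{flow}
v_i=\bigl[\epsilon^{-1}(P^\dagger-P)z_i^p+s^{p-1}P^\dagger(b_iv_i)^p\bigr]_0\qquad(i=1,2).
\end{equation}
Multiplied by $\epsilon$, these are the differences between the equations of $Y$ at $(f^\dagger,z^\dagger)$ and at $(f,z)$. So besides the projection $\mathrm{pr}:I\to Y$ we have a map $\mathrm{pr}^\dagger:I\to Y$, once we shrink $I$ to the open set where $z_1^\dagger\notin X(h_1)$. Both maps preserve $s$ and $a$. The right side of \eqref{flow} involves the $v_i$ only through their $p$-th powers, whether we write it in terms of $(f,z)$ or of $(f^\dagger,z^\dagger)$. Hence $(\mathrm{pr},x)$ and $(\mathrm{pr}^\dagger,x)$ are both \'etale maps $I\to Y\times\A^1$. The fiber $\mathrm{pr}^{-1}(y)$ is the $x$-line, and $\mathrm{pr}^\dagger$ sends it to $y$.

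We will show that $Q\circ\mathrm{pr}^\dagger-Q\circ\mathrm{pr}$ extends to a regular function $h$ on $I$, equal to $(Ax)^p+Bx$ on this line, where $A+B\neq0$ for a suitable $\varphi$. Smooth base change then gives $\mathrm{pr}^{\dagger*}\sF\cong\mathrm{pr}^*\sF\otimes\sL_\psi(h)$. On the line, this says that the constant complex $\sF_y$ is isomorphic to its twist by the nonconstant sheaf $\sL_\psi((A+B)x)$. Hence $\sF_y=0$.

\emph{The homogeneous form of $Q$.} Put $a_1=1$ and $a_2=a$. Treating the coefficients of $z_i^p$ as independent variables, define $F_i=Pz_i^p$ and
\begin{gather*}
G_i=[F_i]_++s^{p-1}a_i^pG^{\lambda_i},\qquad W_i=[F_i-s^{p-1}a_i^pG^{\lambda_i}]_-+s^{p-1}a_i^pW^{\lambda_i},\\
U_i=F_i-G_i-W_i,\qquad\tilde Q=\Res\bigl((F_1G_2+W_1U_2)f\vartheta\bigr).
\end{gather*}
Then $\tilde Q$ is a polynomial in $s,a,f,z_1^p,z_2^p$. On $Y$ we have $U_i=(a_is)^{p-1}z_i$, and $\tilde Q=\sigma^pQ$ where $\sigma\neq0$. At $s=0$, the $G_i,W_i$ are those of Section 3.

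\emph{The derivative in $f$.} Let $\partial$ be the derivative of functions of $f$ in the direction $\varphi$. Write $g^\flat=f\partial g+\varphi g/2$ and $(g_1,g_2)=\Res(g_1g_2\vartheta)$, so that
\[\partial\Res(g_1g_2f\vartheta)=(g_1^\flat,g_2)+(g_1,g_2^\flat).\]
Since $\kappa+\frac12=0$ in $k$, we have $F_i^\flat=0$, that is, $G_i^\flat+U_i^\flat+W_i^\flat=0$. By \eqref{sizeT}, $G_1G_2^\flat\vartheta$ is a polynomial and $W_2^\flat=O(t^{n-M-1})$. With \eqref{sizeM} this gives $(G_1,G_2^\flat)=(W_1,W_2^\flat)=0$. Therefore
\[\partial\tilde Q=(F_1,G_2^\flat)+(W_1^\flat,U_2)+(W_1,U_2^\flat)=(U_1,G_2^\flat)+(W_1^\flat,U_2).\]
On $Y$ this means
\begin{equation}\label{defB}
\epsilon\,\partial\tilde Q=\sigma^pB,\qquad B:=(z_1,G_2^\flat)+a^{p-1}(W_1^\flat,z_2).
\end{equation}
Now $\epsilon^2$ is divisible by $\sigma^ps$, and $z_i^{\dagger p}-z_i^p=\sigma^p(b_iv_i)^p$. So Taylor expansion shows that $\tilde Q\circ\mathrm{pr}^\dagger-\tilde Q\circ\mathrm{pr}=\sigma^ph$ for a regular function $h$. At $s=0$, this $h$ is $Bx$ plus the derivative of $\tilde Q$ with respect to $(z_1^p,z_2^p)$ in the direction $((b_1v_1)^p,v_2^p)$.

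\emph{The derivative in $z^p$.} From here on we are at $y$, where $U_i=0$. By \eqref{flow}, on the line above $y$ we have $v_i=x\varepsilon_i$, with
\begin{equation}\label{eps}
\varepsilon_i=\partial U_i=-(G_i^\flat+W_i^\flat)/f .
\end{equation}
Denote the derivative in question by a dot. Then $\dot F_i=P(b_i\varepsilon_ix)^p$. As $\Res(G_1\dot G_2f\vartheta)=\Res(W_1\dot W_2f\vartheta)=0$, the derivative of $\tilde Q$ is
\[\Res\bigl((\dot F_1G_2+W_1\dot G_2+W_1\dot U_2)f\vartheta\bigr)=\Res\bigl((\dot F_1G_2+W_1\dot F_2)f\vartheta\bigr).\]
Define $N_i^-$ by $N_i^-dt=C(PW_if\vartheta\,dt)$. The last expression is then $(Ax)^p$, where
\begin{equation}\label{defA}
A:=a^{p-1}\Res(\varepsilon_1N_2)+\Res(\varepsilon_2N_1^-).
\end{equation}

\emph{The sum $A+B$.} From $C(H^2\vartheta\,dt)=\vartheta\,dt$ we get $N_i+N_i^-=z_if\vartheta$. By \eqref{sizeM}, $\Res(gN_i^-)^p=\Res(Pg^pW_if\vartheta)=0$ for every $g=O(t^{-M-1})$. Take $\varphi=\fm u^2\varphi_1$ with $\deg\varphi_1<\deg f_1$. Then $\varphi\in T_u$ and $W_j^\flat/f=O(t^{-M-1})$, so $\Res(N_i^-W_j^\flat/f)=0$. Combining \eqref{defB}, \eqref{eps} and \eqref{defA}, we find
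\[A+B=\Res\frac{N_1G_2^\flat-a^{p-1}N_2G_1^\flat}{f}=\Res\frac{\varphi_1\,(N_1G_2-a^{p-1}N_2G_1)}{2f_1},\]
where the second equality holds because $N_i\,\partial G_j$ is a polynomial. The residue pairing on $k[t]/(f_1)$ is perfect, so the hypothesis provides a $\varphi_1$ with $A+B\neq0$.
\end{proof}

\section{Cohomology and point counts}

\subsection{Review of the cohomological tools}

We recall the following facts from \cite{BBD}, Section 4.1. For an affine quasi-finite morphism, both the direct image and the direct image with compact supports preserve perverse sheaves. If $Y$ is cut out by $M$ equations in a smooth variety of dimension $m+M$, then $\Ql[m]\in{}^pD^{\geq0}(Y)$. If $\sG[m]\in{}^pD^{\geq0}(Y)$ and $B\subset Y$ is closed, then
\begin{equation}\label{depth}
H^i_B(Y,\sG)=0\qquad(i<m-\dim B).
\end{equation}

By Deligne's theorem \cite{De}, the eigenvalues of Frobenius on $H^j_c(Y,\sL_\psi(g))$ have absolute value at most $q^{j/2}$. Let $Y$ be smooth of pure dimension $m$. By Poincar\'e duality, the degrees $i>2\beta$ of its ordinary cohomology contribute $O(q^{\nu(m-\beta)})$ to the exponential sum over $Y(\F_{q^\nu})$, as $\nu\to\infty$. The next lemma makes such estimates uniform in $n$.

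\begin{lemma}\label{uniform}
Let $S_\nu$ be a signed sum of $n^{O_p(1)}$ exponential sums $\sum_{y\in Y(\F_{q^\nu})}\psi(\Tr g(y))$. Assume that each $Y$ is given by $O_p(n)$ equations in $O_p(n)$ variables, and that these equations and $g$ have degree $O_p(1)$. If $S_\nu=O(q^{\nu\beta})$ as $\nu\to\infty$, with any implied constant, then $|S_1|\leq C_p^nq^\beta$, where $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
Katz (\cite{Ka}, Theorem 12) bounds the total dimension of $H_c^*(Y,\sL_\psi(g))$ by an exponential in the number of variables and equations, with a base depending only on the degrees. So $S_\nu$ is a signed sum of the $\nu$-th powers of at most $C_p^n$ complex numbers. After cancelling equal terms of opposite sign, the hypothesis forces each remaining number to have absolute value at most $q^\beta$.
\end{proof}

The lemma applies to $\#Z_1(\F_{q^\nu})$ and to the sum of $\psi(\Tr Q)$ over $Z(\F_{q^\nu})$. Indeed, by Lemma \ref{indep}(i), the conditions defining $Z$ are equivalent to
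\begin{equation}\label{Zcond}
z_1\notin X(h_1),\qquad z_2-\zeta z_1\notin X(h_2)\quad\text{for all }\zeta\in\F_p .
\end{equation}
We expand these $p+1$ conditions by inclusion and exclusion. We then express each condition $z\in X(h)$ through the unique coprime pair $(A,B)$ of Section 2.4, separately for each value of $\deg B$, together with the unique reduced B\'ezout coefficients of this pair. This adds $O(n)$ variables and quadratic equations.

\subsection{One class}

Put $c=c_0/100$. Let $D\subset Y_1$ be the special fiber $s=0$, and let $B\subset D$ be the closed set where $f\in\Delta$. A stratum $S\subset\Delta$ as in Lemma \ref{dim} satisfies both $\dim S\leq(1-c_0)n+1$ and $\dim S\leq n-2r+O(1)$. Averaging these bounds, and noting that the fiber over $f=0$ has dimension $M$, we get
\begin{equation}\label{dimB}
\dim B\leq n-c_0n/2+O(1).
\end{equation}
Recall also that $d\geq n-c_0n/20-O(1)$, and that $\cK_0(f)\subset X(h_1)$ for $f\notin\Delta$, by Lemma \ref{dim}(i).

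The multiplicative monoid $\A^1$ acts on $Y_1$ and $Y_2$ by
\begin{equation}\label{action}
x\cdot(s,\varphi_0)=(xs,x^2\varphi_0),
\end{equation}
fixing $z_1$ and $(z_2:a)$. On $\G_m\times Z_2$, the group $\G_m$ acts only through the first factor.

\begin{proposition}\label{one}
We have $|\#Z_1(\F_q)-q^d|\leq C_p^nq^{d-2cn}$.
\end{proposition}

\begin{proof}
We first show that at each point of $D\setminus B$, the derivative of the equations with respect to $\varphi_0$ is surjective. Otherwise there is a polynomial $\nu\neq0$ of degree less than $M$ such that $\Res(\nu(G_1+W_1)\varphi_1/f_1)=0$ whenever $\deg\varphi_1<\deg f_1$. The term with $W_1$ has no residue, so $f_1$ divides $\nu G_1$. Then $G_1$ has at least $\#\Omega(f)-M\geq n/4$ zeros in $\Omega(f)$. As $z_1\notin\cK_0(f)$, this contradicts Proposition \ref{generic}(i). Hence $Y_1\setminus B$ and $D\setminus B$ are smooth, of pure dimensions $d+1$ and $d$.

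The action \eqref{action} contracts both $Y_1$ and $D$ onto $X\setminus X(h_1)$. This space has the cohomology of a point in degrees less than $2(M-2h_1)-1$. By \eqref{depth} and \eqref{dimB}, the smooth varieties $Y_1\setminus B$ and $D\setminus B$ have the cohomology of a point in degrees at most $4cn$. Their difference is $\G_m\times Z_1$. Therefore $\#Z_1(\F_{q^\nu})=q^{\nu d}+O(q^{\nu(d-2cn)})$, and Lemma \ref{uniform} applies.
\end{proof}

\subsection{Two classes}

\begin{proposition}\label{two}
We have $H^i(Z,\sL_\psi(Q))=0$ for $i\leq4cn$, and
\[\Bigl|\sum_{Z(\F_q)}\psi(\Tr Q)\Bigr|\leq C_p^nq^{d-2cn}.\]
\end{proposition}

\begin{proof}
Let $\pi:Y_2\to Y_1$ be the projection, and let $j$ denote the inclusion of the open set $s\neq0$ in either space. Put $\sG=j_!j^*\sF$. As $J$ and $j$ are affine, $\sF[d+1]$ and $\sG[d+1]$ are perverse. As $\pi$ is proper, $R\pi_*\sG$ is the extension by zero of the direct image of $\sL$ under $\G_m\times Z_2\to\G_m\times Z_1$. This map is affine and quasi-finite, so $R\pi_*\sG[d+1]$ is also perverse.

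Let $\Theta\subset Y_2$ be the closed set where $z_2\in kz_1+X(h_2)$, and put
\[Y^\circ:=Y_2\setminus(\Theta\cup\pi^{-1}B).\]
The open set $as\neq0$ of $Y^\circ$ is $\G_m\times Z$.

\emph{Contraction.} Let $Y$ be $Y_2$ or $Y_2\setminus\Theta$. We claim that $R\Gamma(Y,\sG)=0$, by the usual contraction argument (compare \cite{Sp}). Let $m:\A^1\times Y\to Y$ be the action \eqref{action}. Then $m^*\sG$ is the external product of $\sG$ with the extension by zero of $\Ql$ from $\G_m$ to $\A^1$. The latter sheaf has no cohomology, so neither has $m^*\sG$. Since $m$ has a section, the claim follows.

\emph{Removing $\pi^{-1}B$.} By \eqref{depth} on $Y_1$,
\[H^i_{\pi^{-1}B}(Y_2,\sG)=H^i_B(Y_1,R\pi_*\sG)=0\qquad(i\leq d-\dim B).\]
The fibers of $\Theta\to Y_1$ have dimension at most $2h_2+1$. So \eqref{depth} on $Y_2$ shows that the cohomology of $\sG$ with supports in $\Theta\cap\pi^{-1}B$ vanishes for $i<d-\dim B-2h_2$. By \eqref{dimB}, this bound is at least $c_0n/4-O(1)$. Hence the cohomology of $\sG$ on $Y_2\setminus\Theta$ with supports in $\pi^{-1}B\setminus\Theta$ vanishes in degrees up to $c_0n/4-O(1)$. With the contraction, this gives
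\[H^i(Y^\circ,\sG)=0\qquad(i\leq c_0n/4-O(1)).\]

\emph{Passing from $\sG$ to $\sF$.} The cone $\mathscr H$ of $\sG\to\sF$ is the restriction of $\sF$ to $s=0$, and $\mathscr H[d]\in{}^pD^{\geq0}$. Let $y\in Y^\circ$ be a point with $\mathscr H_y\neq0$. Then $f\notin\Delta$ and $z_1\notin\cK_0(f)$. By Proposition \ref{clean}, $N_1G_2-a^{p-1}N_2G_1$ vanishes on $\Omega(f)$. By Proposition \ref{generic}(ii), it follows that $z_2\in kz_1+\cK_0(f)$. Since $y\notin\Theta$, the space $\cK_0(f)$ is not contained in $X(h_2)$. So $\delta(f)\geq2h_2-O(1)$, by Lemma \ref{dim}(i).

Over a stratum $S$ as in Lemma \ref{dim}, where now $r>r_0$, such points $y$ form a set of dimension at most
\[\dim S+r+r_0+1\leq n-\delta+r_0+O(1)\leq n-\delta/2+O(1)\leq n-h_2+O(1).\]
By \eqref{depth}, $H^i(Y^\circ,\mathscr H)=0$ for $i\leq c_0n/20-O(1)$. Therefore
\[H^i(\G_m\times Z,\sL)=H^i(Y^\circ,\sF)=0\qquad(i\leq c_0n/25=4cn).\]
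The K\"unneth formula gives the first assertion. The second follows from Section 5.1, since $Z$ is smooth of pure dimension $d$.
\end{proof}

\subsection{The average size}

\begin{proof}[Proof of Theorem \ref{main1}]
For $f\in\cA(\F_q)$, let $S_1(f)$ be the number of $\F_q$-solutions $z_1\notin X(h_1)$ of \eqref{maineq} for $\lambda_1$. Let $S_2(f)$ be the sum of $\psi(\Tr Q)$ over the pairs of $\F_q$-solutions for $\lambda_1,\lambda_2$ that satisfy \eqref{Zcond}. Let $S$ denote either $S_1-1$ or $S_2$. With $\mu$ the M\"obius function,
\[\sum_{f\in\cA\cap\cF_n}S(f)=\sum_u\mu(u)\sum_{f\in\cA,\ u^2\mid f}S(f),\]
where $u$ runs over the monic polynomials prime to $\fm$ of degree at most $n/2$.

If $\deg u\leq c_0n/40$, the inner sum is $O(C_p^nq^{n-2\deg u-2cn})$, by Propositions \ref{one} and \ref{two}. For the other $u$ we bound it by the total number of solutions, or of pairs of solutions, of \eqref{maineq}. These form a variety of dimension at most $n+1-2\deg u$, so by Lemma \ref{uniform} the inner sum is $O(C_p^nq^{n-2\deg u})$. Summing over $u$ gives $O(C_p^nq^{n-2cn})$. Put $q_0=C_p^{1/c}$. For $q\geq q_0$ we obtain
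\begin{equation}\label{sieved}
\sum_{f\in\cA\cap\cF_n}S(f)=O(q^{n-cn}).
\end{equation}

Let $f\in\cA\cap\cF_n$. By Proposition \ref{equation} and Lemma \ref{indep}(ii), $S_1(f)/w_0$ is the number of nonzero classes in $\Sel^V$ with localization $\lambda_1$. By the same results and Proposition \ref{residue}, $S_2(f)/w_0^2$ is a fixed root of unity times the sum of $\psi(\pm\langle\alpha_1,\alpha_2\rangle)$ over the independent pairs with localizations $\lambda_1,\lambda_2$. We add up \eqref{sieved} over the boundedly many $\cA$, $\lambda_1$ and $\lambda_2$, and divide by $\#\cF_n\gg q^n$. The average of $\#\Sel^V-1$ is then
\[\#\Lambda/w_0+O(q^{-cn})=\tau^{-1}+O(q^{-cn}),\]
and the average of the sum over independent pairs is $O(q^{-cn})$. Since $\tau_f=\tau$, Lemma \ref{descent} gives (i).

By the same lemma, $\dim\Sel_p(E_f)\equiv\log_p\tau\pmod2$ for every $f\in\cF_n$. So $\#\Sel_p(E_f)$ is either $1$ or at least $p^2$ in the even case, and either $p$ or at least $p^3$ in the odd case. Part (ii) now follows from (i).
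\end{proof}

\end{document}
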